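# The sharp Dini threshold for sums of maximally monotone operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simons' dual criterion and sum theorem for quasidense operators require a conjugate function to dominate the duality product on $E^*\times E^{**}$. We show that this inequality may fail by an amount $\delta(\operatorname{dist}(y^{**},E))$, provided $\int_0\delta(t)t^{-2}\,dt<\infty$. The resulting class of maximally monotone operators is stable under qualified sums. In every nonreflexive Banach space it is strictly larger than the quasidense class, and the integral condition is sharp. In particular, Rockafellar's sum theorem holds in a Banach space if and only if the space is reflexive.

## 1. Introduction

Let $E$ be a nonzero real Banach space, regarded as a subspace of $E^{**}$. Put $Z=E\times E^*$ and $Z^*=E^*\times E^{**}$, with the Euclidean product norms, and set
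$$q(x,x^*)=\langle x,x^*\rangle,\qquad \tilde q(y^*,y^{**})=\langle y^*,y^{**}\rangle,\qquad L(x,x^*)=(x^*,x).$$
We identify operators with their graphs, and write $D(S)$ and $R(S)$ for the domain and range of $S$. For a convex function $f\ge q$ on $Z$, let $M_f=\{f=q\}$. The Fitzpatrick function of a maximally monotone $S$ is
$$\varphi_S(z)=\sup_{a\in S}\,[\langle z,La\rangle-q(a)]=q(z)-\inf_{a\in S}q(z-a).$$
The operator $S$ is *quasidense* if $\inf_{a\in S}[\frac12\|a-z\|^2+q(a-z)]=0$ for every $z\in Z$. For maximally monotone $S$, this is equivalent to $\varphi_S^*\ge\tilde q$, to type (NI), and to type (D) [13, Theorems 6.7 and 6.12, and §10].

### Previously known results

We improve the following two results of Simons [13, Theorems 4.8, 6.1 and 7.3]. For earlier versions, see Marques Alves–Svaiter [8] and Voisei–Zălinescu [14].

* **Dual criterion.** If $f\ge q$ is proper, convex and lower semicontinuous, and $f^*\ge\tilde q$, then $M_f$ is maximally monotone and quasidense.
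* **Sum theorem.** If $S,T$ are maximally monotone and quasidense, and
$$\bigcup_{\lambda>0}\lambda\,[\pi_1\operatorname{dom}\varphi_S-\pi_1\operatorname{dom}\varphi_T]\ \text{ is a closed subspace of }E,\tag{CQ}$$
then $S+T$ is maximally monotone and quasidense.

Here $\pi_1(x,x^*)=x$. Condition (CQ) follows from Rockafellar's condition $D(S)\cap\operatorname{int}D(T)\neq\emptyset$, which suffices for maximality of the sum in reflexive spaces [10]. Known sum theorems without quasidensity use additional structure, such as linearity or assumptions on the convexity or interiors of the domains. See [2, 16] and the introduction of [15].

In the negative direction, Yang [15] disproved Rockafellar's sum conjecture in 2026. His counterexamples cover all spaces with a subspace or quotient isomorphic to $c_0$ or $\ell_1$. They characterize reflexivity among Banach lattices and among spaces with an unconditional basis. This class of spaces omits, for example, James' quasi-reflexive space. Boţ [3] simplified the example on $c_0$ and showed that its domain has nonconvex closure.

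Bauschke, Borwein, Wang and Yao [1] constructed non-quasidense maximally monotone operators in many nonreflexive spaces, and suggested that they exist in all of them.

### New results

**Definition.** The *defect* of a proper convex function $f$ on $Z$ is the nondecreasing function
$$\delta_f(t)=\sup\big\{\big(\tilde q(z^*)-f^*(z^*)\big)_+:\ z^*=(y^*,y^{**}),\ \operatorname{dist}(y^{**},E)\le t\big\}\in[0,\infty].$$
We say that $f$ has *Dini defect* if
$$\int_0^{t_0}\frac{\delta_f(t)}{t^2}\,dt<\infty\quad\text{for some }t_0>0.$$
The defect of a maximally monotone operator $S$ is $\delta_S=\delta_{\varphi_S}$.

Thus $S$ is quasidense exactly when $\delta_S\equiv0$. The two results of Simons are the zero-defect cases of the next two theorems.

**Theorem 1.** *Let $f\ge q$ be proper, convex and lower semicontinuous, with Dini defect. Then $M_f$ is maximally monotone and $\delta_{M_f}\le\delta_f$.*

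**Theorem 2.** *Let $S,T$ be maximally monotone with Dini defect, and assume* (CQ). *Then $S+T$ is maximally monotone and $\delta_{S+T}\le\delta_S+\delta_T$. In particular, $S+T$ has Dini defect.*

Both theorems are sharp in every nonreflexive space.

**Theorem 3.** *Let $E$ be nonreflexive. Let $\psi:[0,\infty)\to[0,\infty)$ be continuous, concave and nondecreasing, with $\psi(0)=0$ and $\int_0^1\psi(t)^2t^{-2}\,dt=\infty$. Then there are a maximally monotone $A$ with $\delta_A\le\psi^2$, and a rank-one operator $Px=\langle x,p\rangle p$ with $p\in E^*$, such that $A+P$ is not maximally monotone.*

*There is also a proper, convex, lower semicontinuous $f\ge q$ with $\delta_f\le\psi^2$ such that $M_f$ is not maximally monotone.*

The operator $P$ is an everywhere defined subdifferential, so $\delta_P=0$ and Rockafellar's condition holds. For example, in any nonreflexive space, the bound $\delta(t)=O(t/\log^b(1/t))$ as $t\downarrow0$ guarantees the sum theorem if and only if $b>1$.

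**Theorem 4.** *Every nonreflexive Banach space $E$ carries:*

1. *a maximally monotone operator with defect $O(t^2)$ that is not quasidense;*
2. *a maximally monotone operator with domain $E$ and bounded range that is not quasidense;*
3. *a maximally monotone operator whose domain and range both have nonconvex closure, and which is not of type* (FPV), *not strongly maximal, and not of type* (ANA).

Part 1 shows that Theorems 1 and 2 are strict extensions in every nonreflexive space. Part 2 answers Problem 10.5 of [13], posed for $c_0$, in the negative. Part 3 supplies, in every nonreflexive space, the three examples requested in the introduction of [13]. Failure of (FPV) on $c_0$ is already in [3].

Combining Theorems 3 and 4 with [10] and [13, Corollary 6.13] gives the following.

**Corollary 5.** *For a Banach space $E$, the following are equivalent.*

1. *$E$ is reflexive.*
2. *$S+T$ is maximally monotone whenever $S,T:E\rightrightarrows E^*$ are maximally monotone and $D(S)\cap\operatorname{int}D(T)\ne\emptyset$.*
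3. *Every maximally monotone operator on $E$ is quasidense.*

**Sources of the methods.** The proof of Theorem 1 combines Ekeland's principle [5] with a concave change of scale, a standard device in the theory of error bounds. In the counterexample, the use of two branches separated by a gap, with a rank-one partner, follows Yang [15]. The scalar function $\tau$ in Section 4.3 also appears in [3]. Those papers use infinitely many linear triangular blocks, descended from the examples of Gossez [6] and Bueno–Svaiter [4]. We replace the blocks by a nonlinear map on a single simplex, which exists in every nonreflexive space.

## 2. Preliminaries and examples

We use the relations
$$\langle z,Lz\rangle=2q(z),\qquad |\tilde q(z^*)|\le\tfrac12\|z^*\|^2,\qquad \tilde q(Lz+z^*)=q(z)+\langle z,z^*\rangle+\tilde q(z^*).$$

Let $f\ge q$ be convex and let $m\in M_f$. Letting $\theta\downarrow0$ in $q(m+\theta(z-m))\le(1-\theta)q(m)+\theta f(z)$, after subtracting $q(m)$ and dividing by $\theta$, gives
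$$f(z)\ge\langle z,Lm\rangle-q(m)\qquad(z\in Z).\tag{1}$$
Hence $M_f$ is monotone and $f^*(Lm)=q(m)$.

If $S$ is maximally monotone, then
$$\varphi_S^*\circ L\ge\varphi_S\ge q,\qquad M_{\varphi_S}=S\tag{2}$$
by [13, Lemmas 6.6 and 6.14]. The Fenchel–Young inequality gives
$$\tilde q(z^*)-\varphi_S^*(z^*)\le\tilde q(Lw-z^*)+(\varphi_S-q)(w)\qquad(w\in Z,\ z^*\in Z^*).\tag{3}$$

The classical non-quasidense operators have Dini defect.

**Example A.** Let $T:E\to E^*$ be monotone and satisfy $\|Tx-Ty\|\le\rho(\|x-y\|)$, where $\rho$ is continuous and nondecreasing with $\rho(0)=0$. Then $T$ is maximally monotone, being continuous, and $\delta_T(t)\le2t\rho(t)$.

Indeed, let $\operatorname{dist}(y^{**},E)\le t<t'$, and choose $x_0\in E$ with $\|y^{**}-x_0\|\le t'$. Given $y^*$ and $\varepsilon>0$, Goldstine's theorem gives $x$ with $\|x-x_0\|\le t'$ and $\langle Tx_0-y^*,x-y^{**}\rangle<\varepsilon$. For $w=(x,Tx)$, the right side of (3) is at most $\varepsilon+2t'\rho(t')$.

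So every Hölder continuous monotone map has Dini defect. This includes Gossez's operator and the tail operator.

**Example B.** Define $V:\ell_1\to c_0$ by $(Vx^*)_j=x_j^*+2\sum_{i>j}x_i^*$, and let $\mathbf 1=(1,1,\dots)$. The Bueno–Svaiter operator $S=\{(-Vx^*,x^*):\langle x^*,\mathbf 1\rangle=0\}$ is maximally monotone, and $\varphi_S$ is the indicator function of $\{(-Vx^*,x^*):x^*\in\ell_1\}$ [1, §3].

Therefore $\varphi_S^*$ is the indicator function of the set where $y^{**}=2\langle y^*,\mathbf 1\rangle\mathbf 1-Vy^*$. On that set, $\tilde q=\langle y^*,\mathbf 1\rangle^2$ and $\operatorname{dist}(y^{**},c_0)=2|\langle y^*,\mathbf 1\rangle|$. Thus $\delta_S(t)=t^2/4$.

## 3. The positive results

### Proof of Theorem 1

Write $\delta=\delta_f$ and $d=f-q\ge0$. For $c\in Z$, the function $f_c(z)=f(z+c)-\langle z,Lc\rangle-q(c)$ satisfies
$$(f_c-q)(z)=d(z+c),\qquad (f_c^*-\tilde q)(z^*)=(f^*-\tilde q)(z^*+Lc)$$
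by [13, Lemma 4.6]. Thus $f_c$ has the same defect as $f$. For maximality, it therefore suffices to assume $0\notin M_f$ and find $w\in M_f$ with $q(w)<0$.

**Step 1: $f$ takes a negative value.** Since $\delta(t)\le2t\int_t^{2t}\delta(r)r^{-2}\,dr$, we have $\delta(t)=o(t)$ and $\delta(0)=0$. Since $f(0)>0$, the Fenchel–Moreau theorem gives $z^*$ with $f^*(z^*)<0$.

If $f\ge0$, then $f^*(0)\le0$. By convexity, for $0<t<1$,
$$tf^*(z^*)\ge f^*(tz^*)\ge t^2\tilde q(z^*)-\delta(t\|z^*\|).$$
Dividing by $t$ and letting $t\downarrow0$ gives a contradiction.

Fix $w_0$ with $f(w_0)<0$, and put $\beta=-q(w_0)$. Then $0\le d(w_0)<\beta$. Choose $\kappa\in(0,1)$ with $d(w_0)<\kappa^2\beta$.

**Step 2: two auxiliary functions.** There is a continuous nondecreasing $\eta:(0,\infty)\to(0,\infty)$ such that
$$\int_0^1\frac{dr}{\eta(r)}<\infty,\qquad \tfrac12\eta(r)^2+\delta(\eta(r))<(1-\kappa^2)r\quad(r>0).\tag{4}$$
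To construct it, choose $t_1>0$ such that $\delta(2t_1)$ and $\int_0^{2t_1}\delta(t)t^{-2}\,dt$ are finite. Put
$$W(t)=\frac1{1-\kappa^2}\Big(t^2+\frac1t\int_t^{2t}\delta(r)\,dr\Big)\qquad(0<t\le t_1).$$
The average in this formula equals $\int_1^2\delta(tr)\,dr$ and lies between $\delta(t)$ and $\delta(2t)$. So $W$ is continuous and strictly increasing, and $W(0+)=0$.

Let $\eta=W^{-1}$ on $(0,W(t_1)]$, and let $\eta=t_1$ beyond this interval. The second part of (4) follows from $W(\eta(r))\le r$. The first follows from Tonelli's theorem:
$$\int_0^{W(t_1)}\frac{dr}{\eta(r)}=\frac{W(t_1)}{t_1}+\int_0^{t_1}\frac{W(t)}{t^2}\,dt<\infty.$$

Next define
$$\chi(r)=\begin{cases}0,&r\ge0,\\-\kappa\sqrt{-r},&-\beta\le r\le0,\\-2\kappa\sqrt\beta+\kappa\beta/\sqrt{-r},&r\le-\beta.\end{cases}$$
This function is bounded and continuous. On $(-\infty,0)$ it is $C^1$, with $0\le\chi'(r)\le\kappa/(2\sqrt{-r})$.

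**Step 3: Ekeland's principle.** For $\varepsilon>0$, put
$$\Psi(r)=\sqrt r+2\varepsilon\int_0^r\frac{ds}{\eta(s)},\qquad F(z)=\Psi(d(z))+\chi(q(z))+\varepsilon\|z\|,$$
with $\Psi(\infty)=\infty$. The function $\Psi$ is continuous, increasing and concave, and is $C^1$ on $(0,\infty)$. The function $F$ is lower semicontinuous and bounded below.

Since $\sqrt{d(w_0)}<\kappa\sqrt\beta$, we can fix $\varepsilon$ so small that $F(w_0)<0$. Ekeland's principle gives $w\in Z$ such that
$$F(w)\le F(w_0)<0,\qquad F(z)+\varepsilon\|z-w\|\ge F(w)\quad(z\in Z).\tag{5}$$
In particular, $q(w)<0$ and $d(w)<\infty$. It remains to show that $d(w)=0$.

**Step 4: $d(w)=0$.** Suppose that $r=d(w)>0$. Put
$$\lambda=\frac{\chi'(q(w))}{\Psi'(r)}\ge0,\qquad\gamma=\frac{\varepsilon}{\Psi'(r)}.$$
Since $\Psi'(r)=1/(2\sqrt r)+2\varepsilon/\eta(r)$, we have
$$-\lambda^2q(w)\le\kappa^2r,\qquad2\gamma\le\eta(r).\tag{6}$$

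Let $z\in\operatorname{dom}f$ and $z_\theta=w+\theta(z-w)$. By convexity of $f$ and concavity of $\Psi$, as $\theta\downarrow0$,
$$\begin{aligned}\Psi(d(z_\theta))-\Psi(r)&\le\theta\Psi'(r)\,[f(z)-f(w)-\langle z-w,Lw\rangle]+O(\theta^2),\\ \chi(q(z_\theta))-\chi(q(w))&=\theta\chi'(q(w))\langle z-w,Lw\rangle+o(\theta),\\ \|z_\theta\|-\|w\|&\le\theta(\|z\|-\|w\|).\end{aligned}$$
Apply (5) at $z_\theta$, divide by $\theta\Psi'(r)$, and let $\theta\downarrow0$. We find that $w$ minimizes the convex function
$$z\mapsto f(z)-(1-\lambda)\langle z,Lw\rangle+\gamma\|z\|+\gamma\|z-w\|.$$

All terms except $f$ are continuous, so the subdifferential sum rule applies. It gives $j^*,b^*$ in the unit ball of $Z^*$, with $\langle w,j^*\rangle=\|w\|$, such that
$$z^*:=(1-\lambda)Lw+v^*\in\partial f(w),\qquad v^*:=-\gamma(j^*+b^*).$$
Then $\langle w,v^*\rangle\le0$, and $\|v^*\|\le\eta(r)$ by (6). The second coordinate of $z^*$ is therefore within $\eta(r)$ of $E$. Hence
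$$\begin{aligned}f(w)&=\langle w,z^*\rangle-f^*(z^*)\\&\le\langle w,z^*\rangle-\tilde q(z^*)+\delta(\eta(r))\\&=(1-\lambda^2)q(w)+\lambda\langle w,v^*\rangle-\tilde q(v^*)+\delta(\eta(r)).\end{aligned}$$
Subtracting $q(w)$ and using (4) and (6), we obtain
$$r\le\kappa^2r+\tfrac12\eta(r)^2+\delta(\eta(r))<r.$$
This contradiction proves that $M_f$ is maximally monotone.

Finally, (1) gives $\varphi_{M_f}\le f$. Thus $\varphi_{M_f}^*\ge f^*$, and $\delta_{M_f}\le\delta_f$. ∎

### Proof of Theorem 2

**Lemma 6.** *Let $S,T$ be maximally monotone and satisfy* (CQ). *There is a proper, convex, lower semicontinuous $f\ge q$ with $M_f\subset S+T$ and $\delta_f\le\delta_S+\delta_T$.*

*Proof.* As in [13, §5], put
$$h(x,x^*)=\inf_{u^*+v^*=x^*}[\varphi_S(x,u^*)+\varphi_T(x,v^*)].$$
Then $h$ is convex, $h\ge q$, and $h$ is proper by (CQ). Under these conditions and (CQ), the Simons–Zălinescu theorem [12, Theorem 4.2] states that
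$$h^*(y^*,y^{**})=\min_{u^*+v^*=y^*}[\varphi_S^*(u^*,y^{**})+\varphi_T^*(v^*,y^{**})].\tag{7}$$
Let $f$ be the lower semicontinuous envelope of $h$. Then $f^*=h^*$, and $f\ge q$ because $q$ is continuous. The same $y^{**}$ occurs in all three terms of (7), so $\delta_f\le\delta_S+\delta_T$.

If $(y,y^*)\in M_f$, then $f^*(y^*,y)=\langle y,y^*\rangle$ by (1). By (7) and (2), there are $u^*,v^*$ with $u^*+v^*=y^*$ and
$$\varphi_S(y,u^*)+\varphi_T(y,v^*)\le\langle y,u^*\rangle+\langle y,v^*\rangle.$$
By (2) again, $u^*\in Sy$ and $v^*\in Ty$. ∎

Under the hypotheses of Theorem 2, this $f$ has Dini defect. By Theorem 1, $M_f$ is maximally monotone. It is contained in the monotone operator $S+T$, so the two are equal. Also $\delta_{S+T}\le\delta_f\le\delta_S+\delta_T$. ∎

## 4. A construction in every nonreflexive space

From now on, $E$ is nonreflexive.

### 4.1 A simplex

Choose $p\in E^*$ and $e\in E$ with $\|p\|=1$ and $\langle e,p\rangle=1$. The hyperplane $\ker p$ is nonreflexive. By James' characterization of reflexivity [7], there are bounded sequences $(x_j)_{j\ge1}$ in $\ker p$ and $(x_i^*)_{i\ge1}$ in its dual such that
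$$\langle x_j,x_i^*\rangle=1\quad(i\le j),\qquad\langle x_j,x_i^*\rangle=0\quad(i>j).$$
Extend each $x_i^*$ to $E$ by $\langle e,x_i^*\rangle=0$. Put
$$C=\Big\{\sum_j\mu_jx_j:\ \mu_j\ge0,\ \sum_j\mu_j=1\Big\},\qquad K=2\sup_i\|x_i^*\|,\qquad\Delta=\operatorname{diam}C.$$
The coefficients of $x\in C$ are $\mu_j(x)=\langle x,x_j^*-x_{j+1}^*\rangle$.

The bounded convex set $C$ is closed. Indeed, $x_i^*\to0$ pointwise on the closed span of $(x_j)$. So if $y_n\in C$ and $y_n\to y$, the coefficient vectors of $y_n$ converge coordinatewise to a nonnegative vector with sum $\langle y,x_1^*\rangle-\lim_i\langle y,x_i^*\rangle=1$. They therefore converge in $\ell_1$, and $y\in C$.

Let $\widetilde C$ be the weak\* closure of $C$ in $E^{**}$. Since $C$ is weakly closed, $\widetilde C\cap E=C$.

For $x\in C$, define functions on $[0,\infty)$ by
$$m_x(t)=\mu_j(x)\quad(j-1\le t<j),\qquad u_x(t)=\int_t^\infty m_x(r)\,dr.$$
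Thus $u_x$ decreases from $1$ to $0$ and depends affinely on $x$.

### 4.2 A family of nonlinear maps

Let $H:[0,\infty)\to[0,\infty)$ be continuous and concave, with $H(0)=0$. Assume that $H$ is $C^1$ on $(0,\infty)$, with $H'>0$. Put
$$G(r)=\int_1^rH'(t)^2\,dt\qquad(r>0).$$
Then $G$ is increasing, concave and $C^1$. Concavity of $H$ gives $(r-\beta)H'(r)\le H(r)-H(\beta)$ for $r>\beta\ge0$. Consequently,
$$\int_\beta^\alpha(r-\beta)G'(r)\,dr\le\tfrac12\big(H(\alpha)-H(\beta)\big)^2\qquad(0\le\beta\le\alpha).\tag{8}$$
In particular, $\int_0^1|G|=\int_0^1rG'(r)\,dr<\infty$.

For $\alpha>0$ and $x\in C$, the numbers $g_j=\int_{j-1}^jG(\alpha+u_x(t))\,dt$ decrease to $G(\alpha)$. Hence the series
$$B_\alpha x=g_1x_1^*+\sum_{i\ge2}(g_i-g_{i-1})x_i^*$$
converges absolutely in $E^*$. We have $\langle e,B_\alpha x\rangle=0$ and $\langle x_j,B_\alpha x\rangle=g_j$. It follows that
$$\langle y,B_\alpha x\rangle=\int_0^\infty G(\alpha+u_x)\,m_y\,dt\quad(y\in C),\qquad\langle x,B_\alpha x\rangle=\int_0^1G(\alpha+r)\,dr.\tag{9}$$

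**Lemma 7.** *For $x,y\in C$ and $\alpha,\beta>0$,*
$$\langle x-y,B_\alpha x-B_\beta y\rangle\ge-\tfrac12\big(H(\alpha)-H(\beta)\big)^2.$$

*Proof.* Define $\Phi(U,V)=\int_V^U(r-V)G'(r)\,dr$ for $U\ge V>0$, and extend $\Phi$ symmetrically to $(0,\infty)^2$. For $U\ge V$,
$$\partial_1\Phi=(U-V)G'(U),\qquad\partial_2\Phi=G(V)-G(U).$$
Both expressions vanish on the diagonal, so $\Phi$ is $C^1$. By symmetry and the concavity of $G$, the inequalities
$$\partial_1\Phi\le G(U)-G(V),\qquad\partial_2\Phi\le G(V)-G(U)$$
hold on all of $(0,\infty)^2$.

Now let $U=\alpha+u_x$ and $V=\beta+u_y$. Almost everywhere, $-U'=m_x\ge0$ and $-V'=m_y\ge0$. By (9),
$$\begin{aligned}\langle x-y,B_\alpha x-B_\beta y\rangle&=\int_0^\infty\big(G(U)-G(V)\big)(m_x-m_y)\,dt\\&\ge-\int_0^\infty\frac d{dt}\Phi(U,V)\,dt\\&=\Phi(\alpha+1,\beta+1)-\Phi(\alpha,\beta).\end{aligned}$$
The result follows from $\Phi\ge0$ and (8). ∎

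### 4.3 The operator

We consider two choices of continuous functions $\tau:\mathbb R\to\mathbb R$ and $\varepsilon:\mathbb R\to[0,1]$.

* **Case I.** Put $\tau\equiv0$ and $\varepsilon\equiv1$.
* **Case II.** Assume that $G(0+)=-\infty$. Put
$$\tau(s)=\operatorname{sgn}(s)(|s|-1)_+,\qquad\varepsilon(s)=H^{-1}\big(\min\{|\tau(s)|,H(1)\}\big).$$
Then $\varepsilon(s)>0$ exactly when $|s|>1$.

In both cases,
$$(s-s')(\tau(s)-\tau(s'))\ge(\tau(s)-\tau(s'))^2\ge\big(H(\varepsilon(s))-H(\varepsilon(s'))\big)^2.\tag{10}$$
For $s\in\mathbb R$, $x\in C$ and $\alpha>0$, put
$$w(s,x,\alpha)=(se+x,\ \tau(s)p+B_\alpha x),$$
$$N(x)=\{\nu\in E^*:\ \langle e,\nu\rangle=0,\ \ \langle y-x,\nu\rangle\le0\ \text{ for all }y\in C\}.$$
The set $N(x)$ is the normal cone to the closed convex set $\mathbb Re+C$ at $se+x$. Define
$$A=\{w(s,x,\varepsilon(s))+(0,\nu):\ \varepsilon(s)>0,\ x\in C,\ \nu\in N(x)\}.$$

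**Proposition 8.** *In both cases, $A$ is maximally monotone and $\delta_A(t)\le2H(Kt)^2$ for all $t\ge0$.*

*Proof.* **Step 1: monotonicity.** Let $a=w(s',y,\varepsilon(s'))+(0,\nu')\in A$. For all $s\in\mathbb R$, $x\in C$ and $\alpha>0$, Lemma 7 gives
$$q(a-w(s,x,\alpha))\ge(s'-s)(\tau(s')-\tau(s))-\tfrac12\big(H(\alpha)-H(\varepsilon(s'))\big)^2.\tag{11}$$
Using (10) and $\frac12(u+v)^2\le u^2+v^2$, we obtain
$$q(a-w(s,x,\alpha))\ge-\big(H(\alpha)-H(\varepsilon(s))\big)^2.\tag{12}$$
Take $\alpha=\varepsilon(s)>0$. Adding $(0,\nu)$ to $w(s,x,\alpha)$, with $\nu\in N(x)$, increases the left side by $\langle x-y,\nu\rangle\ge0$. Hence $A$ is monotone.

**Step 2: points away from the simplex.** Every $z^*\in Z^*$ can be written as
$$z^*=(y^*,se+\xi),\qquad\xi\in E^{**},\quad\langle p,\xi\rangle=0.$$
We claim that
$$\xi\notin\widetilde C\quad\Longrightarrow\quad\inf_{a\in A}\tilde q(La-z^*)=-\infty.\tag{13}$$
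Choose $\nu\in E^*$ with $\langle\nu,\xi\rangle>\sup_C\nu$. Since $C$ is bounded, this inequality survives small perturbations of $\nu$. By the Bishop–Phelps theorem, the functionals that attain their supremum on $C$ are dense. So we may assume that $\nu$ attains its supremum at some $x\in C$.

Subtracting $\langle e,\nu\rangle p$, we may also assume that $\nu\in N(x)$. For $\lambda>0$, the point $a_\lambda=w(2,x,\varepsilon(2))+(0,\lambda\nu)$ belongs to $A$, and
$$\tilde q(La_\lambda-z^*)=\text{const}+\lambda\langle\nu,x-\xi\rangle\to-\infty\qquad(\lambda\to\infty).$$
This proves (13).

**Step 3: maximality.** Let $c=(se+x,y^*)$, with $x\in\ker p$, be monotonically related to $A$. Applying (13) to $Lc$ gives $x\in\widetilde C\cap E=C$.

Suppose first that $\varepsilon(s)>0$. Given $s'\in\mathbb R$ and $y\in C$, put $s_\theta=s+\theta(s'-s)$. For small $\theta>0$, test $c$ against $w(s_\theta,x+\theta(y-x),\varepsilon(s_\theta))\in A$. Divide by $\theta$ and let $\theta\downarrow0$, using dominated convergence in (9). This gives
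$$\langle(s'-s)e+y-x,\ \tau(s)p+B_{\varepsilon(s)}x-y^*\rangle\ge0.$$
Thus $y^*-\tau(s)p-B_{\varepsilon(s)}x\in N(x)$, and $c\in A$.

Suppose next that $\varepsilon(s)=0$. Then we are in Case II and $|s|\le1$. We derive a contradiction.

Put $b=\langle e,y^*\rangle$. Choose $s_k$ with $|s_k|>1$ such that $s_k\to1$ if $b\ge0$, and $s_k\to-1$ if $b<0$. Then $\alpha_k:=\varepsilon(s_k)\to0$ and
$$\lim_k\,(s_k-s)(\tau(s_k)-b)\le0.$$
Fix $\theta\in(0,1)$ and put $y_n=(1-\theta)x+\theta x_n$. Testing $c$ against $w(s_k,y_n,\alpha_k)$ gives
$$0\le(s_k-s)(\tau(s_k)-b)+\langle y_n-x,B_{\alpha_k}y_n\rangle+\theta\Delta\|y^*\|.$$
As $n\to\infty$, we have $u_{y_n}\to\theta+(1-\theta)u_x$ pointwise. By (9) and dominated convergence, the middle term tends to
$$\int_0^1G(\alpha_k+r)\,dr-\frac1{1-\theta}\int_\theta^1G(\alpha_k+r)\,dr.$$
Now let $k\to\infty$. Since $G$ is increasing and integrable near $0$, dominated convergence gives
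$$0\le\int_0^\theta G-\frac\theta{1-\theta}\int_\theta^1G+\theta\Delta\|y^*\|.$$
Dividing by $\theta$, we obtain
$$0\le G(\theta)+\frac1{1-\theta}\int_0^1|G|+\Delta\|y^*\|.$$
This is false for small $\theta$, because $G(0+)=-\infty$. Hence $A$ is maximally monotone.

**Step 4: the defect.** Let $z^*=(y^*,y^{**})$, with $y^{**}=se+\xi$ as in Step 2. If $\xi\notin\widetilde C$, then $\varphi_A^*(z^*)=\infty$ by (3) and (13). So assume that $\xi\in\widetilde C$. The numbers $v_i=\langle x_i^*,\xi\rangle$ then decrease from $v_1=1$ to a limit $\sigma\ge0$.

Let $x_\infty^*$ be the weak\* limit of $(x_i^*)$ along a free ultrafilter $\mathcal U$. It vanishes at $e$ and on $C$, so $\langle x_\infty^*,y^{**}\rangle=0$. For every $y\in E$, we therefore have $\lim_{\mathcal U}\langle x_i^*-x_\infty^*,y^{**}-y\rangle=\sigma$. Hence
$$\sigma\le K\operatorname{dist}(y^{**},E).\tag{14}$$

For all $h\in E^*$ and $n\ge1$,
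$$\langle h,\xi\rangle\le\sum_{j<n}(v_j-v_{j+1})\langle x_j,h\rangle+v_n\sup_{j\ge n}\langle x_j,h\rangle.\tag{15}$$
Indeed, this holds for $\xi\in C$, and both sides are weak\* continuous functions of $\xi$.

Fix $\alpha>0$ and $n\ge1$. Choose $k\ge n$ with $\langle x_k,y^*\rangle\ge\sup_{j\ge n}\langle x_j,y^*\rangle-1/n$. Put
$$x=\sum_{j<n}(v_j-v_{j+1})x_j+v_nx_k\in C,\qquad h=y^*-B_\alpha x,\qquad w=w(s,x,\alpha).$$
For $j\ge n$, we have $G(\alpha)\le\langle x_j,B_\alpha x\rangle\le G(\alpha+v_n)$. By (15) and the concavity of $G$,
$$\tilde q(Lw-z^*)=\langle h,\xi-x\rangle\le v_n\Big(\frac1n+G(\alpha+v_n)-G(\alpha)\Big)\le\frac1n+v_n^2H'(\alpha)^2.$$
By (12), $(\varphi_A-q)(w)\le(H(\alpha)-H(\varepsilon(s)))^2$. Apply (3) and let $n\to\infty$:
$$\tilde q(z^*)-\varphi_A^*(z^*)\le\sigma^2H'(\alpha)^2+\big(H(\alpha)-H(\varepsilon(s))\big)^2.$$
Take $\alpha=\varepsilon(s)+\rho$ with $\rho>\sigma$. By concavity of $H$, each term on the right is at most $H(\rho)^2$. Letting $\rho\downarrow\sigma$ and using (14) completes the proof. ∎

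## 5. Proof of Theorem 3

Put
$$H(t)=\frac12\int_0^1\psi(rt/K)\,dr.$$
Then $H$ is continuous and concave, and
$$\tfrac14\psi(t/K)\le H(t)\le\tfrac12\psi(t/K).$$
For $t>0$, we have $H(t)=\frac1{2t}\int_0^t\psi(r/K)\,dr$. So $H$ is $C^1$ on $(0,\infty)$, with $tH'(t)=\frac12\psi(t/K)-H(t)$. This is positive, because $\psi$ is nondecreasing and $\psi(t/K)>0=\psi(0+)$.

By Hardy's inequality,
$$4\int_0^1H'(t)^2\,dt\ge\int_0^1\frac{H(t)^2}{t^2}\,dt=\infty.$$
Thus $G(0+)=-\infty$. Let $A$ be the operator of Case II. By Proposition 8, it is maximally monotone and $\delta_A\le\psi^2$.

For $\alpha>0$, put $c_\alpha=w(0,x_1,\alpha)=(x_1,B_\alpha x_1)$. Let $a=(se+y,a^*)\in A$, with $y\in C$. We have $s\tau(s)=|\tau(s)|+\tau(s)^2$ and $0\le H(\varepsilon(s))\le|\tau(s)|$. So (11) gives
$$q(a-c_\alpha)\ge|\tau(s)|-\tfrac12H(\alpha)^2.\tag{16}$$

Let $Px=\langle x,p\rangle p$. The point of $A+P$ corresponding to $a$ is $a+(0,sp)$. Since $|s|>1$,
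$$q\big(a+(0,sp)-c_\alpha\big)=q(a-c_\alpha)+s^2\ge1-\tfrac12H(\alpha)^2.$$
For small $\alpha$, the point $c_\alpha$ is therefore monotonically related to $A+P$. But $x_1\notin D(A)$, since $|\langle\cdot,p\rangle|>1$ on $D(A)$. Hence $A+P$ is not maximally monotone.

Finally, apply Lemma 6 to $A$ and $P$. The resulting $f$ satisfies $\delta_f\le\psi^2$. The set $M_f$ is contained in the nonmaximal monotone operator $A+P$, so it is not maximally monotone. ∎

## 6. Proof of Theorem 4

In either case of the construction, (9) and the definition of $N(y)$ give
$$\liminf_{j\to\infty}\langle y-x_j,a^*\rangle\ge\int_0^1G(\varepsilon(s)+r)\,dr-G(\varepsilon(s))\tag{17}$$
whenever $(se+y,a^*)\in A$ with $y\in C$.

**Part 1.** Take Case I with $H(t)=t$, so that $G(r)=r-1$. By Proposition 8, $A$ is maximally monotone and $\delta_A(t)\le2K^2t^2$.

Let $\xi$ be a weak\* cluster point of $(x_j)$ in $E^{**}$. Every $a^*\in R(A)$ vanishes at $e$. Hence (17) gives $\tilde q(La-(0,\xi))\ge\frac12$ for all $a\in A$. A quasidense set satisfies $\inf_{a}\tilde q(La-z^*)\le0$ for every $z^*$ [13, Theorem 3.5]. So $A$ is not quasidense.

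**Part 2.** Keep the operator $A$ of Part 1, and let $Q$ be the closed ball of radius $K$ about $0$ in $E^*$. Since $0\le g_j\le1$, the monotone set
$$A_0=\{(se+x,B_1x):s\in\mathbb R,\ x\in C\}$$
lies in $E\times Q$. By Zorn's lemma, there is a $T\supset A_0$ that is maximal among monotone subsets of $E\times Q$.

The Debrunner–Flor lemma (see [9, §1]) states the following. If $Q$ is weak\* compact and convex, $T\subset E\times Q$ is monotone and $x\in E$, then some $(x,x^*)$ with $x^*\in Q$ is monotonically related to $T$. Hence $D(T)=E$.

If $(x,x^*)\in Z$ is monotonically related to $T$, testing at $x+v$ gives $\langle v,x^*\rangle\le K\|v\|$ for every $v\in E$. So $x^*\in Q$, and $(x,x^*)\in T$. Thus $T$ is maximally monotone, with full domain and bounded range.

Let $\mathcal N$ be the normal cone operator of $\mathbb Re+C$. It is a subdifferential, so it is quasidense [13, Example 3.2]. The monotone operator $T+\mathcal N$ contains $A$, and therefore equals $A$. If $T$ were quasidense, Theorem 2 would give $\delta_A=0$, contrary to Part 1.

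**Part 3.** Take Case II with $H(t)=2\sqrt t$. Then $G=\log$ and $\varepsilon(s)\le\tau(s)^2/4$. The right side of (17) is at least $-1-\log\varepsilon(s)$. Below, $a=(se+y,a^*)$ denotes a point of $A$, with $y\in C$.

*Domain.* The functional $p$ maps $D(A)$ onto $\{s:|s|>1\}$, so $\overline{D(A)}$ is not convex. Operators of type (FPV) have convex domain closure [11, Theorem 44.2]. Hence $A$ is not of type (FPV).

*Range.* We have $\langle e,a^*\rangle=\tau(s)$, which takes both signs. By (17),
$$\Delta\|a^*\|\ge-1-\log\big(\langle e,a^*\rangle^2/4\big).$$
So no element of $\overline{R(A)}$ vanishes at $e$, and $\overline{R(A)}$ is not convex.

*Strong maximality.* This property requires that $Ax\cap Q\neq\emptyset$ whenever $x\in E$, the set $Q\subset E^*$ is nonempty, weak\* compact and convex, and
$$\max_{x^*\in Q}q(a-(x,x^*))\ge0\quad\text{for all }a\in A.$$
Take $x=x_1$ and $Q=B_1x_1+[-2,2]p$. Given $a$, choose $x^*=B_1x_1-2\operatorname{sgn}(s)p$. By (16) with $\alpha=1$,
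$$q(a-(x_1,x^*))\ge-2+2|s|>0.$$
Since $Ax_1=\emptyset$, the operator $A$ is not strongly maximal.

*Type* (ANA). This property requires that, for each $(x,x^*)\notin A$, there be $(z_n,z_n^*)\in A$ with $z_n\ne x$, $z_n^*\ne x^*$ and
$$\frac{\langle z_n-x,z_n^*-x^*\rangle}{\|z_n-x\|\,\|z_n^*-x^*\|}\to-1.$$
Take $(x,x^*)=c_\alpha\notin A$, with $0<\alpha<1$. Suppose that $q(a-c_\alpha)<0$. By (16), we have $q(a-c_\alpha)\ge-2\alpha$ and $|\tau(s)|<2\alpha$. Hence $\varepsilon(s)<\alpha^2$. By (9),
$$\lim_j\langle y-x_j,B_\alpha x_1\rangle\le\log(1+\alpha)-\log\alpha\le1-\log\alpha.$$
Combining this with (17) gives
$$\Delta\|a^*-B_\alpha x_1\|\ge\log(1/\alpha)-2.$$
Also $\|se+y-x_1\|\ge|s|>1$. For sufficiently small $\alpha$, every negative value of the quotient is therefore at least
$$-\frac{2\alpha\Delta}{\log(1/\alpha)-2}>-\frac12.$$
Hence $A$ is not of type (ANA). ∎
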